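\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathcal{T}}
\newcommand\eps{\epsilon}

\begin{document}

\title[Triangle decompositions and latin squares]{Triangle decompositions of dense 3-partite graphs and the Daykin--H\"aggkvist conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the minimum degree threshold for fractional triangle decompositions of 3-partite graphs is exactly $3/4$. Adding stability and absorption arguments, we prove the conjecture of Daykin and H\"aggkvist for all large $n$: a partial latin square of order $n$ can be completed if no row, column or symbol is used more than $n/4$ times. A stronger conjecture for 3-partite graphs turns out to be false.
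\end{abstract}

\maketitle

\section{Introduction}

\subsection{Decompositions}

A $K_3$-\emph{decomposition} of a graph $G$ is a set of triangles using each edge exactly once. A \emph{fractional} $K_3$-decomposition gives the triangles nonnegative weights so that those on any one edge have total weight $1$. Nash-Williams \cite{NW} conjectured that a large graph of order $n$ and minimum degree at least $3n/4$ has a $K_3$-decomposition whenever its degrees are even and its size is a multiple of three. Barber, K\"uhn, Lo and Osthus \cite{BKLO} reduced the asymptotic form of this conjecture to its fractional version. Delcourt and Postle \cite{DP} recently proved the fractional version, by a discharging argument in the dual linear program, and then the conjecture itself.

\subsection{Decompositions in the partite setting}

A spanning subgraph $G$ of $K_{n,n,n}$ is \emph{locally balanced} if each vertex $v$ has the same number $d(v)$ of neighbors in each of the other two partite sets. This is necessary even for a fractional decomposition. Let $\tau_F(3)$ be the infimum of all $\tau$ such that, for large $n$, every locally balanced $G$ with $\delta(G)\ge 2\tau n$ has a fractional $K_3$-decomposition. Barber, K\"uhn, Lo, Osthus and Taylor showed that this number also governs exact decompositions.

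\begin{thm}[\cite{BKLOT}, Corollary 1.6]\label{integralize}
Let $\eps>0$ and $n\ge n_0(\eps)$. Every locally balanced spanning subgraph $G$ of $K_{n,n,n}$ with $\delta(G)\ge 2(\tau_F(3)+\eps)n$ has a $K_3$-decomposition.
\end{thm}

It is known that $\tau_F(3)\ge 3/4$. Bowditch and Dukes \cite{BD} gave the upper bound $0.96$. This was lowered to $0.92$ by Yu and Feng \cite{YF}, to $0.8$ by He and Cheng \cite{HC}, and to $0.769$ by Allsop, Bowtell, Lesgourgues and Petrova \cite{ABLP}. Our first main result closes the gap.

\begin{thm}\label{main}
For every $n$, each locally balanced spanning subgraph $G$ of $K_{n,n,n}$ with $\delta(G)\ge 3n/2$ has a fractional $K_3$-decomposition. Consequently $\tau_F(3)=3/4$.
\end{thm}

Call the partite sets $A,B,C$ and orient all edges as $A\to B\to C\to A$. Then triangles become directed $3$-cycles, and local balance says that in- and out-degrees agree. In this language we prove more.

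\begin{thm}\label{local}
Let $G$ be a digraph in which each vertex $v$ has in- and out-degree $d(v)$, and let $\T$ be a family of directed triangles of $G$. Suppose every arc $uv$ lies in at least $\frac23\max\{d(u),d(v)\}$ members of $\T$. Then $G$ has a fractional decomposition into members of $\T$.
\end{thm}

Like \cite{Gar,DP,HC,ABLP}, we work with the dual program. Dual solutions can be shifted by vertex potentials; He and Cheng choose the shift using a minimum-weight matching, and Allsop et al.\ by minimizing an $\ell^1$-norm. We instead bound the negative part of the solution by vertex weights of least $\ell^{4/3}$-norm. The Lagrange multipliers of this problem tell us which triangle inequalities to add up, and nothing is lost in doing so.

It was conjectured in \cite{BKLOT} (see also \cite[Conjecture 1.1]{ABLP}) that, for large $n$, the hypotheses of Theorem~\ref{main} give an exact decomposition. There is a parity obstruction.

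\begin{prop}\label{parity}
For every $n\equiv 4\pmod 8$ there is a locally balanced spanning subgraph of $K_{n,n,n}$ which is regular of degree $3n/2$ and has no $K_3$-decomposition.
\end{prop}

\subsection{Latin squares}

A \emph{partial latin square} of order $n$ is an $n\times n$ array, some of whose cells hold one of $n$ symbols, with no symbol repeated in a row or column. It is $c$-\emph{dense} if each row, column and symbol is used at most $cn$ times. Its entries form edge-disjoint triangles of $K_{n,n,n}$, and completing it means decomposing the remaining edges into triangles.

Daykin and H\"aggkvist \cite{DH} conjectured that every $1/4$-dense partial latin square can be completed, and Wanless \cite{Wan} showed that $1/4$ cannot be increased. Small positive densities were handled in \cite{CH,Gus,Bart}. The best earlier result is density $0.231$ for large $n$, from \cite{ABLP}. Theorems~\ref{integralize} and \ref{main} immediately give every density below $1/4$. In view of Proposition~\ref{parity}, reaching $1/4$ itself requires using that the missing edges form triangles. This is our second main result.

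\begin{thm}\label{latin}
For all sufficiently large $n$, every $1/4$-dense partial latin square of order $n$ can be completed.
\end{thm}

The plan of combining fractional stability with absorption follows \cite{DP}. We do not compute how large $n$ must be, and the conjecture remains open for small orders.

\subsection{Organization of the paper}

Section~\ref{sec-dual} normalizes the dual system, and Section~\ref{sec-pf} proves Theorems~\ref{main} and \ref{local} and Proposition~\ref{parity}. Section~\ref{sec-stab} studies near-equality in that proof. Section~\ref{sec-abs} gives a general criterion for exact decompositions, which is used in Section~\ref{sec-latin} to prove Theorem~\ref{latin}. Section~\ref{sec-discuss} has further consequences and questions.

\section{The dual system}\label{sec-dual}

From now on, triangles are directed and subgraphs are identified with their characteristic vectors. A vector on the arcs is a \emph{circulation} if its in- and out-sums agree at every vertex. Let $W$ be the inclusion matrix of arcs versus members of $\T$, and let $N(uv)=\{z: uvz\in\T\}$ be the set of \emph{apexes} of $uv$. Call $y\in\R^{E(G)}$ \emph{feasible} if its sum over each member of $\T$ is nonnegative. By Farkas' lemma, $W\lambda=g$ has a solution $\lambda\ge0$ if and only if $y\cdot g\ge0$ for every feasible $y$.

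\begin{lemma}\label{normal}
For any $y\in\R^{E(G)}$ there are numbers $a_v\ge0$ and $p_v$ on the vertices, and $x(e)\ge0$ on the arcs, such that
\[ s(uv):=y(uv)+p_u-p_v+a_u^3+a_v^3 \]
is nonnegative and vanishes when $x(uv)>0$, and such that $\sum_v x(uv)=\sum_v x(vu)=a_u$ for each $u$.
\end{lemma}

\begin{proof}
Minimize $\frac32\sum_v|\mu_v|^{4/3}$ over real $\mu,p$ subject to $y(uv)+p_u-p_v+\mu_u+\mu_v\ge0$ for all arcs. The allowed $\mu$ form a nonempty polyhedron, so the minimum is attained. The objective is differentiable and the constraints are linear, so there are multipliers $x(e)\ge0$ supported on the tight constraints. Stationarity in $p_u$ says that the in- and out-sums of $x$ at $u$ are equal. Stationarity in $\mu_u$ says that they add up to $2\mu_u^{1/3}$. Put $a_u=\mu_u^{1/3}$.
\end{proof}

For any circulation $g$ the potentials cancel, giving
\begin{equation}\label{total}
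y\cdot g=\sum_{uv}g(uv)\bigl(s(uv)-a_u^3-a_v^3\bigr).
\end{equation}
They also cancel around a triangle. So, if $y$ is feasible,
\begin{equation}\label{tri}
s(uv)+s(vz)+s(zu)\ge 2(a_u^3+a_v^3+a_z^3)\qquad\text{for } uvz\in\T.
\end{equation}
We shall combine these inequalities with the help of
\[ \theta(a,b,c)=\frac34\cdot\frac{a^2+b^2}{a^3+b^3+c^3}\qquad(a,b>0,\ c\ge0). \]

\begin{lemma}\label{share}
There is a function $k(a,c)\ge0$, defined for $a,c\ge0$ not both zero, such that $k(a,c)+k(c,a)=2$ and
\[ a\,\theta(a,b,c)\le \tfrac12k(a,c). \]
Moreover, for each $\eps>0$ there is $\kappa>0$ such that the left side may be multiplied by $1+\kappa$ whenever $\max\{a,b,c\}>(1+\eps)\min\{a,b,c\}$.
\end{lemma}

\begin{proof}
The function $\sigma(k)=2k^3/(3k^2+1)$ increases from $0$ to $16/13$ on $[0,2]$. For $k+l=2$, direct calculation gives
\[ \sigma(k)+\sigma(l)=1+\frac{3(1-kl)^2}{(3k^2+1)(3l^2+1)}. \]
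Define $k_0=k_0(a,c)$ by $\sigma(k_0)=a^3/(a^3+c^3)$. It follows that $k_0(a,c)+k_0(c,a)\le2$, with equality only for $a=c$. For $a>0$, the AM--GM inequality gives $3ab^2\le a^3/k_0^2+2k_0b^3$. Hence
\[ 3a^3+3ab^2\le(3+k_0^{-2})a^3+2k_0b^3=2k_0(a^3+b^3+c^3), \]
that is, $a\theta\le k_0/2$. Take $k(a,c)=2k_0(a,c)/(k_0(a,c)+k_0(c,a))\ge k_0(a,c)$.

For the last claim, suppose $2a\theta/k\to1$ along a sequence of triples. The ratio $k_0/k$ is continuous in $a^3/(a^3+c^3)\in[0,1]$ and equals $1$ only at $a=c$, so $c/a\to1$. Then $b/a$ is bounded, and the equality case of AM--GM forces $b/a\to1$.
\end{proof}

\section{Proof of the fractional result}\label{sec-pf}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $y$ be feasible and apply Lemma~\ref{normal}. Consider
\begin{equation}\label{sum}
\Sigma=\sum_{uv:\,x(uv)>0}\ \sum_{z\in N(uv)}x(uv)\,\theta(a_u,a_v,a_z)\bigl(s(vz)+s(zu)\bigr).
\end{equation}
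A fixed arc $zu$ occurs here in two ways: through arcs leaving $u$, with apex $z$, and through arcs entering $z$, with apex $u$. The $x$-values of these arcs sum to at most $a_u$ and $a_z$, respectively. By Lemma~\ref{share}, the coefficient of $s(zu)$ is either zero or at most $\frac12k(a_u,a_z)+\frac12k(a_z,a_u)=1$. Therefore $\sum_e s(e)\ge\Sigma$.

On the other hand, $s(uv)=0$ in every term of (\ref{sum}). So (\ref{tri}) and the hypothesis give
\[ \Sigma\ge\frac32\sum_{uv}x(uv)(a_u^2+a_v^2)|N(uv)|\ge\sum_{uv}x(uv)\bigl(a_u^2d(u)+a_v^2d(v)\bigr)=2\sum_v a_v^3d(v). \]
By (\ref{total}) with $g=\mathbf1$, we get $y\cdot\mathbf1\ge0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Each vertex misses at most $n/4$ vertices of each other partite set. So an arc $uv$ has at least $d(u)-n/4\ge\frac23d(u)$ apexes, and likewise at least $\frac23d(v)$. Theorem~\ref{local} applies.

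For completeness we recall the lower bound. Let $n=4m$, and take sets $V_j$ of size $2m$ for $j\in\Z_6$, with partite sets $V_j\cup V_{j+3}$. Include all arcs from $V_j$ to $V_{j+1}$, called \emph{crossing}, and an $r$-regular bipartite graph of \emph{inner} arcs from $V_{j+2}$ to $V_j$. Then $d(v)=2m+r$ for all $v$. There are $24m^2$ crossing arcs and $12mr$ inner arcs, and every triangle has an inner arc. So there is no fractional decomposition when $r=m-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{parity}]
Use the same construction with $r=m$ odd. Halve each $V_j$ into $V_j^0$ and $V_j^1$. For $j\ne0$ let the inner arcs be all those from $V_{j+2}^i$ to $V_j^i$, and for $j=0$ all those from $V_2^i$ to $V_0^{1-i}$.

By the count above, each triangle of a decomposition has exactly one inner arc. So it meets $V_j,V_{j+1},V_{j+2}$ for some $j$, its \emph{type}. Let $\alpha_j$ count the triangles of type $j$ meeting both $V_j^1$ and $V_{j+1}^1$, and let $\beta_j$ count those meeting both $V_{j+1}^1$ and $V_{j+2}^1$. Then $\alpha_j+\beta_{j-1}=m^2$ for all $j$, and $\alpha_j=\beta_j$ for $j\ne0$. Summing shows that $\alpha_0+\beta_0$ is even.

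But $\alpha_0+\beta_0$ counts the triangles of type $0$ meeting $V_1^1$. Of the $2m^2$ arcs from $V_0$ to $V_1^1$, exactly $m^2$ lie in triangles of type $5$, one for each inner arc leaving $V_1^1$. Hence $\alpha_0+\beta_0=m^2$, which is odd.
\end{proof}

\section{Stability}\label{sec-stab}

Here and in Section~\ref{sec-latin} we consider a sequence of $1/4$-dense partial latin squares with $n\to\infty$, and we pass to subsequences freely. Let $H$ be the union of the given triangles and $G$ its complement in $K_{n,n,n}$. Thus $H$ consists of at most $n^2/4$ arc-disjoint triangles, at most $n/4$ at each vertex. Asymptotic notation refers to the sequence, and `almost all' means all but a proportion $o(1)$.

Call the sequence \emph{split} if $|H|=3n^2/4-o(n^2)$ and the vertices can be divided into two \emph{sides}, each with $n/2+o(n)$ vertices of every partite set, so that only $o(n^2)$ arcs of $H$ cross between the sides.

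\begin{prop}\label{stab}
Let $g$ be a circulation on $G$ with $1-o(1)\le g\le1$. Let $\T$ consist of the triangles of $G$, except for $o(n)$ at each arc. If $g$ is not a nonnegative combination of members of $\T$, then some subsequence is split.
\end{prop}

\begin{proof}
Take a feasible $y$ with $y\cdot g<0$ and apply Lemma~\ref{normal}. By (\ref{total}),
\begin{equation}\label{near}
(1-o(1))\sum_e s(e)<2\sum_v a_v^3d(v).
\end{equation}
In particular $a\ne0$. Rescale so that $\sum_v a_v^3=3n$.

\smallskip
\emph{Step 1: almost all $a_v$ are close to $1$.}
Put $\omega(uv)=x(uv)(a_u^2+a_v^2)$, so that $\sum\omega=6n$. Call a triple $u,v,z$ \emph{even} if $a_u,a_v,a_z$ are within a factor $1+\eps$ of each other. By Lemma~\ref{share}, we may multiply the uneven terms of (\ref{sum}) by $1+\kappa$ and still have all coefficients at most $1$. This gives
\[ \sum_e s(e)\ge(2-o(1))\sum_v a_v^3d(v)+\frac{3\kappa}2\sum_{uv}\omega(uv)\,\bigl|\{z\in N(uv): u,v,z\text{ is uneven}\}\bigr|. \]
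By (\ref{near}) the last sum is $o(n^2)$ for each fixed $\eps$, and hence for some $\eps=\eps(n)\to0$. So, apart from arcs of total $\omega$-weight $o(n)$, every arc is \emph{typical}: all but $o(n)$ of its at least $n/2-o(n)$ apexes give even triples.

Arcs with $a_u,a_v<1/2$ have $\omega$-weight at most $3n/4$. So some typical arc has an end of value $\alpha\ge1/2$. Its apexes show that $\alpha\le2$. By pigeonhole, choose $\beta\in[\sqrt\eps,2\sqrt\eps]$ such that only $o(n)$ values $a_v$ lie within $3\eps$ of $\alpha\pm\beta$. Let $S=\{v:|a_v-\alpha|\le\beta\}$.

The arcs between $S$ and its complement have total $x$-weight $o(n)$, since each is atypical or has an end among those $o(n)$ vertices. Thus $x/\alpha$ is, up to an error $o(n)$, a fractional perfect matching between any two partite sets of $S$. These therefore have a common size $\zeta n+o(n)$, where we may take $\zeta$ constant, and $\zeta\ge1/2$.

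For $x$-almost every arc $uv$ in $S$, all but $o(n)$ apexes lie in $S$. So all but $o(n)$ of the vertices outside $S$ in the third partite set are joined in $H$ to $u$ or $v$. Summing with weights $x(uv)/\alpha$, we find at least $3\zeta(1-\zeta)n^2-o(n^2)$ arcs of $H$ between $S$ and its complement. The degrees of $H$ allow at most $\frac32(1-\zeta)n^2+o(n^2)$ such arcs, so $\zeta\in\{\frac12,1\}$. Each triangle of $H$ contains at most two such arcs, giving at most $n^2/2$ in all. Hence $\zeta=1$.

Every typical arc now has both values equal to $\alpha+o(1)$. Since $\sum\omega=6n$, it follows that $\alpha\to1$ and $\sum_{v\notin S}a_v^3=o(n)$.

\smallskip
\emph{Step 2: most vertices have many near-twins.}
Define $t$ on the arcs of $K_{n,n,n}$ by $t=\min\{s/6,1\}$ on $G$ and $t=1$ on $H$. By (\ref{near}),
\begin{equation}\label{mean}
\sum_e t(e)\le\tfrac13|G|+|H|+o(n^2)=n^2+\tfrac23|H|+o(n^2)\le\tfrac32n^2+o(n^2).
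\end{equation}
By (\ref{tri}), for $u,v\in S$ we have $t(uv)+t(vz)+t(zu)\ge1-o(1)$ for all but $o(n)$ choices of $z$. By K\"onig's theorem applied to the support of $x$, there is a permutation $\pi$, sending each partite set to the next, with $t(u,\pi u)=0$ for almost all $u$.

Write $I_v=t(\cdot,v)$ and $O_v=t(v,\cdot)$. Write $\approx$ for distance $o(1)$ in the $\ell^1$-norm divided by $n$. Suppose $uv$ is a random arc of $K_{n,n,n}$, each of whose ends is uniform up to $o(1)$ in total variation, and that $t(uv)$ has mean $o(1)$. Then with probability $1-o(1)$,
\begin{equation}\label{linked}
I_u+O_v\approx1.
\end{equation}
Indeed, for random $z$ the sum $t(zu)+t(vz)$ is almost always at least $1-o(1)$, while its mean is at most $1+o(1)$ by (\ref{mean}).

Apply this to the arcs $(u,\pi u)$. We see that (\ref{mean}) is asymptotically tight, so $|H|=3n^2/4-o(n^2)$ and $H$ is almost regular. Now take a random arc $zu$ of $H$, and put $v=\pi u$ and $v'=\pi^{-1}z$. Since $t(zu)=1$, relation (\ref{linked}) for $uv$ and $v'z$ shows that $t(vz)$ and $t(uv')$ have mean $o(1)$. So (\ref{linked}) also holds for $vz$ and $uv'$. Therefore, almost always,
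\begin{equation}\label{twin}
I_v\approx1-O_z\approx I_{v'}\quad\text{and}\quad O_v\approx1-I_u\approx O_{v'}.
\end{equation}
In particular, almost every vertex $v$ has at least $n/4-o(n)$ vertices whose profile $(I,O)$ is $o(1)$-close to its own.

\smallskip
\emph{Step 3: blocks.}
Take a maximal disjoint family of these balls; there are at most four in each partite set. Pass to a subsequence and merge balls whose distance tends to zero. This partitions almost all vertices into at most twelve \emph{blocks} of linear size. Profiles within a block are $o(1)$-close, and profiles in different blocks of one partite set are bounded apart. Since both its rows and its columns are almost constant on blocks, $t$ is within $o(n^2)$ in $\ell^1$ of a function with a constant value $\tau(X,Y)$ on each pair of blocks. Distinct blocks have distinct $\tau$-profiles.

Write $X\to Y$ if $\pi$ sends $\Omega(n)$ vertices of $X$ into $Y$. Then (\ref{linked}) gives
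\begin{equation}\label{block}
\tau(Z,X)+\tau(Y,Z)=1\quad\text{for all blocks $Z$ of the third partite set.}
\end{equation}
So $X$ determines $\tau(Y,\cdot)$. It also determines $\tau(\cdot,Y)$: given $X'$, choose $Z\to X'$, and then $\tau(X',Y)=1-\tau(Y,Z)$. Thus $Y=f(X)$ for a function $f$. As $\pi$ is a bijection, $f$ permutes the blocks and preserves their sizes up to $o(n)$.

By (\ref{twin}), almost every arc of $H$ goes from $f^2(X)$ to $X$ for some $X$. In particular $\tau(f^2(X),X)=1$ for all $X$. Each block meets $\Omega(n^2)$ of the arc-disjoint triangles of $H$, so $f^6(X)=X$. If $f^3(X)=X$, then both terms of (\ref{block}) with $Z=f^2(X)$ would equal $1$. So all orbits of $f$ have length six. Assigning their blocks alternately to two sides shows that the subsequence is split.
\end{proof}

\begin{cor}\label{weights}
If no subsequence is split, then for some constant $c>0$ and all large $n$, the graph $G$ has a fractional decomposition giving every triangle weight between $c/n$ and $1/(cn)$.
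\end{cor}

\begin{proof}
Let $g$ be $\mathbf1$ minus $c_0/n$ times the sum of all triangles of $G$. By Proposition~\ref{stab}, for some constant $c_0>0$ and large $n$, we can write $g$ as a nonnegative combination of triangles avoiding any prescribed family with at most $c_0n$ members at each arc.

Choose $\lambda\ge0$ with $W\lambda=g$ to minimize $\sum_T\max\{0,\lambda_T-1/(c_0n)\}^2$. At most $c_0n$ triangles at each arc have $\lambda_T>1/(c_0n)$. If there were any, a small move toward a solution avoiding them would decrease the sum. So there are none. Now add $c_0/n$ to every weight.
\end{proof}

\section{From fractional to exact decompositions}\label{sec-abs}

Theorem~\ref{integralize} does not reach degree $3n/2$, so we need a substitute. Its proof uses the iterative absorption method of \cite{BKLO,BKLOT}, organized as in \cite{Min}.

Let $G$ be an oriented graph on $N$ vertices with a family $\T$ of triangles. The \emph{link} of $v$ is the bipartite graph on $N^+(v)\cup N^-(v)$ whose edges are the $ab$ with $vab\in\T$. Fix $\phi:E(G)\to\{-2,\dots,2\}^2$ with sum zero on every member of $\T$, and extend it linearly. A vector is \emph{admissible} if it is a circulation on which $\phi$ vanishes. A walk may use arcs in either direction, and we identify it with the corresponding signed sum of arcs. Consider these conditions.

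\begin{enumerate}
\item[(C1)] There is $\lambda:\T\to[c/N,1/(cN)]$ with $\|W\lambda-\mathbf1\|_\infty\le\eta$.
\item[(C2)] For all $v$, all $a\in N^+(v)$ and all $b\in N^-(v)$, the link of $v$ has at least $cN^2$ walks of length three from $a$ to $b$.
\item[(C3)] Any two vertices, equal or not, have at least $cN$ common neighbors, ignoring directions.
\item[(C4)] For at least $cN^{12}$ tuples $Q$ of $12$ vertices, $\phi$ takes the same set of values on the integer circulations of $G[Q]$ as on those of $G$.
\item[(C5)] For each set $S$ of at most $17$ vertices, there are at least $cN^m$ tuples $Q$ of $m$ vertices such that every admissible integer vector on $G[S]$ is an integer combination of members of $\T$ inside $S\cup Q$.
\end{enumerate}

\begin{thm}\label{exact}
For all $c>0$ and $m$ there are $\eta>0$ and $N_0$ with the following property. If $N\ge N_0$, conditions \textup{(C1)--(C5)} hold, and $G$ is admissible, then $G$ decomposes into members of $\T$.
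\end{thm}

We need three tools. The first uses coning from a random vertex, as in \cite{LM}.

\begin{lemma}\label{correct}
Assume \textup{(C3)--(C5)}. Every admissible $f$ equals $W\nu$ for some $\nu$ with $\|\nu\|_\infty=O(\|f\|_\infty/N)$, the constant depending only on $c$ and $m$. Every admissible integer vector is an integer combination of members of $\T$.
\end{lemma}

\begin{proof}
Choose at random a vertex $o$, a tuple $Q_0$ as in (C4), and for each $v$ a walk $P_v$ of length two from $o$ to $v$. The values of $\phi$ on integer circulations form a free abelian group. So $\phi$ has a linear right inverse $\psi$ from this group to the integer circulations of $G[Q_0]$.

For $e=uv$, put $C'_e=P_u+e-P_v$ and $C_e=C'_e-\psi(\phi(C'_e))$. Then $C_e$ is admissible and involves at most $17$ vertices. Since $f$ is admissible, $f=\sum_e f(e)C_e$. Write each $C_e$ as an integer combination of triangles using a random tuple from (C5). Only finitely many configurations occur, so all coefficients can be taken to be $O(1)$. Any single outcome proves the second claim.

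For the first, take expectations. The random vertices used for $e$ have joint density $O(1)$ relative to the uniform distribution. So a triangle with $j$ vertices outside $e$ is used for $e$ with probability $O(N^{-j})$. For a fixed triangle there are $O(N^{j-1})$ such arcs $e$, where $j=1,2,3$.
\end{proof}

The second tool uses octahedral exchanges, familiar from \cite{Kee}. In a \emph{blow-up} of $(G,\T)$, each vertex is given clones, and each triangle of $\T$ is present for all choices of clones.

\begin{lemma}\label{absorber}
Suppose a subgraph $L$ of $G$ is an integer combination of members of $\T$. Then a sufficiently large blow-up contains a graph $A_L$, with no arc between original vertices, such that both $A_L$ and $A_L\cup L$ decompose into triangles of the blow-up.
\end{lemma}

\begin{proof}
There is a multigraph $A$ on the original vertices with decompositions $\mathcal P$ of $A+L$ and $\mathcal M$ of $A$. We modify all three objects.

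First, for each triangle $T$ in either list, add new clones of its vertices and the nine arcs completing an octahedron. The faces of the octahedron fall into two decompositions. Replace $T$ by the four faces of the decomposition not containing it, and add the other three faces to the other list. Now each old arc $uv$ of $A$ lies in triangles $uvz\in\mathcal P$ and $uvz'\in\mathcal M$, where $z\ne z'$ are new vertices.

Second, for each such arc, take new clones $u^*,v^*$. Replace $uv$ by $uv^*,u^*v^*,u^*v$, and join $u^*,v^*$ to $z,z'$. In $\mathcal P$ replace $uvz$ by $uv^*z$, $u^*vz$, $u^*v^*z'$. In $\mathcal M$ replace $uvz'$ by $uv^*z'$, $u^*vz'$, $u^*v^*z$. The lists still decompose $A+L$ and $A$. The graph $A$ now has no parallel arcs, and each of its arcs has a new end.
\end{proof}

The third tool is a special case of a theorem of Ehard, Glock and Joos.

\begin{thm}[\cite{EGJ}, Theorem 1.2]\label{nibble}
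Let $\gamma>0$ and $\Delta\ge\Delta_0(\gamma)$. Consider a $3$-uniform hypergraph with at most $\Delta^{10}$ edges, degrees at most $\Delta$ and codegrees at most $1$. Given at most $\Delta^{10}$ sets of edges, each of size at least $\Delta^{3/2}$, there is a matching with at least $(1-\gamma)|F|/\Delta$ edges in each given set $F$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{exact}]
Choose constants
\[ c,1/m\gg\rho\gg1/q\gg\gamma\gg\eta\gg1/m_0\gg1/K\gg1/N_0, \]
with $q$ prime. Constants implicit in $O(\cdot)$ depend only on $c$ and $m$. Fix a projective plane of order $q$, with points denoted $p$ and lines denoted $\ell$.

\smallskip
\emph{Nested sets.}
Choose a random chain $V(G)=U_0\supset\dots\supset U_h$ with $|U_{i+1}|=\lfloor\rho|U_i|\rfloor$ and $m_0\le|U_h|\le2m_0/\rho$. Put $U_{h+1}=\emptyset$. Divide each \emph{layer} $U_i\setminus U_{i+1}$ randomly and equitably into \emph{cells}, indexed by all pairs $(p,\ell)$.

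Each of (C1)--(C5) concerns averages, over tuples of vertices, of bounded functions indexed by at most $17$ fixed vertices. Let $Y$ be $U_{i+1}$ or a nonempty union of cells from layers $i$ and $i+1$. Given $U_i$, the set $Y$ is a uniformly random subset of linear size. By the bounded differences inequality, with probability at least $1-\exp(-|U_i|^{1/4})$, all these averages with fixed vertices in $U_i$ change by at most $|U_i|^{-1/3}$ on passing from $U_i$ to $Y$.

These errors and failure probabilities have small sums. So with probability at least $1/2$ the chain is \emph{good}: (C1)--(C5) hold with parameters $c/2$ and $2\eta$ in every such $Y$, even for fixed vertices in $U_i\setminus Y$. Here $\lambda$ is rescaled by $N/|Y|$.

\smallskip
\emph{Absorbers.}
At least half of the ordered $|U_h|$-sets are ends of good chains. A positive proportion of them induce the same labelled arcs and triangles. By Erd\H{o}s's theorem \cite{Erd} that dense hypergraphs contain large complete partite subhypergraphs, we may choose a good chain for which $(G[U_h],\T[U_h])$ extends to a blow-up in $(G,\T)$ with $2K^2$ clones of each vertex.

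By Lemmas~\ref{correct} and \ref{absorber}, each admissible subgraph $L$ of $G[U_h]$ has a graph $A_L$ in this blow-up. Choose these with disjoint sets of new vertices, at most $K$ in all, lying outside the largest $U_j$ of size at most $K^2$. Move the new vertices into a cell of layer $0$. Each affected set has size at least $\rho q^{-5}K^2$, so the conditions still hold with $c/3$ and $3\eta$.

Let $A=\bigcup A_L$ and $G_0=G-A$, which is admissible. It suffices to cover all arcs of $G_0$ outside $G[U_h]$ by arc-disjoint triangles of $G_0$ from $\T$. What remains is then some admissible $L$, and $A\cup L$ decomposes.

\smallskip
\emph{Covering a layer.}
For $i<h$, let $X_\ell$ be the union of the cells of layer $i$ with line $\ell$. Let $Y_p$ be the union of the cells of layer $i+1$ with point $p$, and put $Y_\ell=\bigcup_{p\in\ell}Y_p$. Let $R_i$ consist of all arcs between $X_\ell$ and $Y_\ell$, over all $\ell$, and put $R_h=\emptyset$.

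Suppose the uncovered graph $G_i\subseteq G[U_i]$ is admissible, contains $R_i\cup G[U_{i+1}]$, and misses at most $\rho|U_i|$ arcs of $G[U_i]$ at each vertex. This holds for $i=0$. We obtain $G_{i+1}$ in four steps. Write $M=|U_i|$ and $G'=G_i-R_i-G[U_{i+1}]$. Then $G[U_i]-G'$ has maximum degree $O(\rho M)$.

(1) \emph{Weights.} We have $R_i=\sum_\ell(G[X_\ell\cup Y_\ell]-G[X_\ell]-G[Y_\ell])$. Applying (C1) to these sets and to $U_{i+1}$ shows that $G'$ is within $\eta'=O(q^2\eta)$ of an admissible vector, in the $\infty$-norm. Restrict the weights $\lambda$ on $U_i$ to the triangles of $G'$. The error $f=G'-W\lambda$ has norm $O(\rho)$.

While $\|f\|_\infty>4\eta'$, apply Lemma~\ref{correct} in $U_i$ to an admissible vector within $\eta'$ of $f$, and add the resulting weights on the triangles of $G'$ to $\lambda$. Each arc of $G'$ lies in $O(\rho M)$ omitted triangles. So the new error is at most $\eta'+O(\rho)\|f\|_\infty\le\|f\|_\infty/2$. In total each weight changes by $O(\rho/M)$. We end with positive weights $O(1/M)$ on the triangles of $G'$ in $\T$, with error at most $4\eta'$.

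(2) \emph{Most arcs.} Keep each triangle independently with probability $c'M\lambda_T$, for a suitable $c'=c'(c)>0$. By Chernoff's bound, we may assume every arc of $G'$ lies in $(1\pm5\eta')c'M$ kept triangles. Regard these triangles as hyperedges on the arcs, and apply Theorem~\ref{nibble} to the sets of kept triangles at each vertex. This covers $G'$ except for a graph of maximum degree $\gamma M$.

(3) \emph{The remaining arcs of $G'$.} By (C1), each arc has at least $c|Z|/4$ apexes in each cell $Z$ of layer $i+1$. For an arc between $X_\ell$ and $X_{\ell'}$, use a cell whose point lies on both lines. For an arc between $X_\ell$ and $a\in U_{i+1}$, use a cell whose point lies on $\ell$; if $a$ is in layer $i+2$, also require that the line of the cell avoid the point of $a$.

The other two arcs of the triangle then lie in $R_i\cup G[U_{i+1}]$ but not in $R_{i+1}\cup G[U_{i+2}]$. Choose the triangles greedily, using no apex more than $\sqrt\gamma M$ times. Only $O(\sqrt\gamma M)$ apexes are ever unavailable, and only $O(\sqrt\gamma M)$ arcs are used at any vertex.

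(4) \emph{The rest of $R_i$.} Treat the vertices $v\in X_\ell$ in turn. The uncovered arcs at $v$ join it to $Y_\ell$, equally many in each direction. We seek a perfect matching on their other ends in the link of $v$, using uncovered arcs between distinct sets $Y_p$. Such arcs are never used for another line. As $|X_\ell|\le\rho|Y_\ell|$, the available graph arises from the link of $v$ in $Y_\ell$ by deleting $O(\rho|Y_\ell|)$ vertices and $O(\rho|Y_\ell|)$ edges at each vertex.

If Hall's condition fails, there are nonempty sets $S,T$ in its two parts, with no edge between them, whose complements $\bar S,\bar T$ satisfy $|\bar T|<|S|$. The weights from (C1) give every vertex weighted degree $1\pm O(\rho)$. So there is weight only $O(\rho|Y_\ell|)$ between $\bar S$ and $\bar T$, and hence only $O(\rho|Y_\ell|^2)$ edges. But every walk of length three from a vertex of $S$ to a vertex of $T$ has its middle edge there. This contradicts (C2).

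Step (4) uses only arcs of $R_i$ and arcs inside layer $i+1$. Together, steps (3) and (4) use at most $(q+1)\max|X_\ell|+O(\sqrt\gamma M)\le\rho|U_{i+1}|$ arcs of $G[U_{i+1}]$ at any vertex. So $G_{i+1}$ has the required properties.
\end{proof}

\section{Completing latin squares}\label{sec-latin}

Suppose Theorem~\ref{latin} fails, and take a sequence of counterexamples with $G$ and $H$ as in Section~\ref{sec-stab}. In each of three cases we remove some triangles from $G$, if necessary, and apply Theorem~\ref{exact} to the rest.

Call a collection of integer vectors \emph{fillable} if, for constants $c,m$ independent of $n$, each member is an integer combination of triangles of $\T$ on its own vertices together with $Q$, for at least $cN^m$ tuples $Q$ of $m$ vertices. In proving fillability we may take bounded sums, and we may introduce boundedly many auxiliary vertices with $\Omega(n)$ choices each. The admissible integer vectors on $17$ vertices have a basis of bounded size and norm. So (C5) follows if admissible integer vectors of bounded $\ell^1$-norm are fillable.

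\subsection{No subsequence is split}

Let $\T$ consist of all triangles and put $\phi=0$. Corollary~\ref{weights} gives (C1), the degree bound gives (C2) and (C3), and (C4) is trivial.

For (C5), consider a closed walk of bounded length. Each passage through a vertex of $C$ can be rerouted through its link, by adding and subtracting triangles. So assume the walk lies in $G[A\cup B]$. Any three vertices of $A$ have at least $n/4$ common neighbors in $B$, so the walk reduces to $4$-cycles $ubu'b'$.

Call such a $4$-cycle \emph{good} if its vertices have at least $\eps n$ common neighbors in $C$. Good cycles are fillable, being signed sums of four triangles. So is a cycle which splits into two good ones through any of $\eps n$ common neighbors of $u,u'$, or of $b,b'$. We claim that some constant $\eps>0$ covers all $4$-cycles in this way.

Otherwise, take a cycle $ubu'b'$ which fails for some $\eps\to0$. The $H$-neighborhoods of its four vertices almost partition $C$. Let $C_1$ be the union of those of $b$ and $b'$, and put $C_0=C\setminus C_1$. Let $B_1\subseteq B$ be the common neighborhood of $u,u'$ in $G$, so that $|B_1|\ge n/2$. Almost every $b''\in B_1$ lies in a cycle $ubu'b''$ or $ub'u'b''$ which is not good. It therefore has $n/4-o(n)$ neighbors in $H$ inside $C_1$.

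These arcs almost exhaust the $H$-degrees of both $B_1$ and $C_1$, and $|B_1|=n/2+o(n)$. Similarly there is $A_0\subseteq A$ of size $n/2+o(n)$ whose arcs of $H$ with $C_0$ almost exhaust both sets. As $H$ is a union of arc-disjoint triangles, the subsequence is split, with one side $A_0\cup(B\setminus B_1)\cup C_0$. This contradiction proves the claim, and Theorem~\ref{exact} applies.

\subsection{Preparing a split sequence}

Now let the sequence be split. We may assume that the number of triangles of $G$ lying within a side is either $\Omega(n^3)$ or $o(n^3)$. In the first case, label each vertex by its side, as an element of $\Z_2$.

In the second case, let $F$ be the subgraph of $G$ on one side, with parts $A',B',C'$. Almost all its degrees are $n/4+o(n)$. So for almost every arc $uv$ of $F$, the sets $N_F^-(u)$ and $N_F^+(v)$ are almost complementary. Fixing a suitable $u\in A'$ gives sets $B_1=N_F^+(u)$ and $C_1$, of size $n/4+o(n)$, such that $F$ has almost all arcs from $B_1$ to $C_1$. Applying the same fact to these arcs gives $A_1$ such that $F$ has almost all arcs from $C_1$ to $A_1$ and from $A'\setminus A_1$ to $B_1$. The degrees now force $F$ to be a blow-up of a hexagon, up to $o(n^2)$ arcs. Hence $H$ is, up to $o(n^2)$ arcs, four disjoint complete 3-partite graphs with parts of size $n/4+o(n)$. Label these by the elements $0,1,2,3$ of $\Z_2^2$.

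In both cases the \emph{color} of an arc is the sum of the labels of its ends. Let $r(v)\ge0$ be $n/4$ minus the number of triangles of $H$ at $v$, and put $r=\sum_v r(v)=3n^2/4-|H|$. Let $\xi(v)$ be $r(v)$ plus the number of arcs of $H$ of nonzero color at $v$.

Let $\eps\to0$ so slowly that $\sum_v\xi(v)=o(\eps^2n^2)$ and the label classes in each partite set differ in size by $o(\eps n)$. Give each vertex with $\xi(v)>\eps n$ the most frequent label among its $H$-neighbors. Let $X$ be the set of those which still have $\xi(v)>\eps n$. Then $|X|=o(\eps n)$, and all other vertices have $\xi(v)=o(n)$. At each vertex of $X$, color $0$ is the most frequent color in $H$, up to an error $o(\eps n)$.

Any arc-disjoint triangles meeting $X$ use only $O(|X|)$ arcs at a vertex outside $X$. So these vertices keep almost all their arcs while we cover the arcs at $X$.

\begin{lemma}\label{budget}
Divide the vertices into two sides, each with $n/2+o(n)$ vertices of every partite set. Suppose $b$ arcs of $H$ cross. Let $D$ be twice the number of arcs of $G$ within sides, minus the number which cross. Then $6\mid D$ and $D\ge(1-o(1))(2r+3b)$.
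\end{lemma}

\begin{proof}
Since $G$ is a circulation, $3$ divides $|G|$ and an even number of arcs cross. So $6\mid D$. Let the first side have $n/2+\alpha_i$ vertices in the $i$th partite set. Counting in $K_{n,n,n}$ and in $H$ gives
\[ D=2r+3b+6\sum_{i<j}\alpha_i\alpha_j\ge2r+3b-3\sum_{i<j}(\alpha_i-\alpha_j)^2. \]
Comparing the $H$-degrees of two parts of the first side gives $|\alpha_i-\alpha_j|n/4\le r+b$. So the last sum is $o(r+b)$.
\end{proof}

Removing a triangle within a side lowers $D$ by $6$. Removing any other triangle leaves $D$ unchanged.

\subsection{Two labels}

Here $D=o(n^2)$, and $D=\Omega(\eps n|X|)$ by Lemma~\ref{budget}. First cover the arcs inside $X$ greedily, with apexes outside $X$. Then treat each $z\in X$ in turn.

Let $P_j$ and $Q_j$ be the remaining out- and in-neighbors of $z$ on side $j$. Each set has size at least $n/4-o(n)$, and $|P_0|+|P_1|=|Q_0|+|Q_1|\ge3n/4-o(n)$. Choose $j$ with $k=|P_j|-|Q_{1-j}|\ge0$. There is a matching of $k$ unused arcs between $P_j$ and $Q_j$. For otherwise K\"onig's theorem gives nonempty subsets of these with no unused arc between them and total size above $|P_j|+|Q_j|-k\ge3n/4-o(n)$, whereas each has size at most $n/4+o(n)$.

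Match the rest of $P_j$ with $Q_{1-j}$, and the rest of $Q_j$ with $P_{1-j}$. These pairs of sets have equal linear sizes and are joined almost completely at every vertex, so this is possible. We have used triangles within a side only if $z$ is on side $j$. In that case $k=o(\eps n)$, by the choice of label.

So far we have used $o(\eps n|X|)$ triangles within sides, which is at most $D/6$. There are $\Omega(n^3)$ such triangles. So we can greedily remove more of them until $D=0$, using $o(n)$ arcs at each vertex. Let $G^*$ be what remains, on the vertices outside $X$.

As in Section~\ref{sec-pf}, the graph $G^*$ has parts $V_j$, $j\in\Z_6$, with crossing arcs from $V_j$ to $V_{j+1}$ and inner arcs from $V_{j+2}$ to $V_j$. Each vertex misses $o(n)$ crossing arcs, and has $n/4+o(n)$ inner arcs in each direction. Let $\T$ be the triangles with exactly one inner arc. Let $\phi$ be $2$ on inner arcs and $-1$ on crossing arcs, with second coordinate zero. Then $G^*$ is admissible.

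Constant weights $2/n$ give (C1), and (C3) is immediate. The link of $v\in V_1$ has four parts of linear size, lying in $V_5,V_0,V_2,V_3$ and forming a path. Its outer pairs are almost complete at every vertex, and its middle pair has degrees $n/4+o(n)$. This gives (C2). On integer circulations $\phi$ takes values in $6\Z$, and a hexagon of crossing arcs has value $-6$. This gives (C4).

For (C5), take a bounded admissible integer vector, and use triangles to eliminate its inner arcs. Choose a hexagon of crossing arcs, joined to all the vertices in use wherever the parts allow. Write the vector as a sum of closed walks, and move their vertices onto the hexagon one at a time. We end with a multiple of the hexagon on which $\phi$ vanishes, that is, with zero. Each move subtracts a closed walk $vuv'u'$ of crossing arcs, with $v,v'$ in the same part $V_j$. Call $v,v'$ \emph{tied} if all such walks are fillable. We must show that all pairs are tied.

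If $u$ and $u'$ are joined by an inner arc, the walk is a difference of two triangles. Each vertex of $V_{j\pm1}$ has $\Omega(n)$ inner neighbors in $V_{j\mp1}$ adjacent to $v$ and $v'$. So to tie $v,v'$ it suffices to fill the walks with $u,u'\in V_{j+1}$, or those with $u,u'\in V_{j-1}$. In particular, if all pairs in one part are tied, so are all pairs in the next part, and hence in every part.

Call $v,v'\in V_j$ \emph{companions} if they have at least $\beta n$ common inner neighbors $z$ in $V_{j+2}$, or in $V_{j-2}$. For constant $\beta>0$ companions are tied, since a walk $vuv'u'$ through the part between them and $z$ is a signed sum of four triangles at $z$. Vertices with $\beta n$ common companions are then tied as well.

So we are done unless, for some $\beta\to0$, every $V_j$ has vertices $v,v'$ whose sets of companions $Y,Y'$ share $o(n)$ vertices. The inner out-neighbors of $v$ receive $n^2/16+o(n^2)$ inner arcs, almost all from $Y$. Hence $|Y|\ge n/4-o(n)$, and the same holds for $Y'$. Both bounds must be asymptotically tight. So $Y$ is almost completely joined to the inner out-neighbors of $v$, and similarly to its inner in-neighbors. The same holds for $Y'$ and $v'$.

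It follows that, up to $o(n^2)$ arcs, the inner graph on each side is a blow-up of a hexagon or of two triangles. In the latter case $H$ would be close to a blown-up hexagon on that side, which is impossible for a union of arc-disjoint triangles. So both are hexagons, and $G$ has $o(n^3)$ triangles within sides, contrary to assumption. Thus (C5) holds, and Theorem~\ref{exact} decomposes $G^*$.

\subsection{Four labels}

Write $\{i,i',i''\}=\{1,2,3\}$. A triangle has colors $1,2,3$ (\emph{rainbow}), or $0,i,i$ (\emph{type} $i$), or $0,0,0$. We never use the last kind. Let $6b_i$ be the value of $D$ when the sides are the cosets of $\{0,i\}$. Removing a triangle of type $i$ lowers $b_i$ by one and leaves the other two unchanged. Rainbow triangles change none of them. Also $b_1+b_2+b_3$ is the number of arcs of $G$ of color $0$.

For $z\in X$, let $h_j^+$ and $h_j^-$ count the arcs of $H$ of color $j$ from $z$ to vertices outside $X$, and from those vertices to $z$. Put $h_j=h_j^++h_j^-$ and
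\[ w_i(z)=\tfrac13r(z)+\tfrac12(h_{i'}+h_{i''}). \]
Lemma~\ref{budget} gives $b_i\ge(1-o(1))\sum_{z\in X}w_i(z)$. We shall cover the arcs at $X$ using at most $b_i$ triangles of type $i$.

\smallskip
\emph{Arcs inside $X$.}
Consider such an arc $zz'$. It has at least $n/2-o(n)$ apexes outside $X$. If it has color $i\ne0$, use a rainbow triangle provided $n/100$ of these apexes give one. Otherwise $w_i(z)+w_i(z')\ge n/5$, and we use type $i$.

If it has color $0$, call $i$ \emph{blocked} when fewer than $n/100$ apexes give type $i$. Some type is not blocked. If $i'$ is blocked, use any unblocked $i$; then $w_i(z)+w_i(z')\ge n/10$. If none is blocked, choose $i$ with $w_i(z)\ge\eps n/4$, which is possible because $\xi(z)>\eps n$.

The triangles can be chosen greedily. Each one of type $i$ has a vertex $z\in X$ with $w_i(z)=\Omega(\eps n)$. Since $|X|=o(\eps n)$, we use $o(\sum_z w_i(z))$ triangles of type $i$.

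\smallskip
\emph{Choosing types at each $z\in X$.}
Let $P_j$ and $Q_j$ be the remaining out- and in-neighbors of $z$ in color $j$, and put $g_0=|P_0|+|Q_0|$. Then $\sum_i w_i(z)=g_0-r(z)+o(n)$. Start with $t_i(z)=\lfloor\max\{0,w_i(z)-\beta n\}\rfloor$, where $\beta\to0$ slowly. Then $\sum_i t_i(z)\le g_0$, and $\sum_z t_i(z)$ is at most the current value of $b_i$.

The current $b_i$ still sum to the number of uncovered arcs of color $0$. So we can increase the $t_i(z)$ until $\sum_i t_i(z)=g_0$ for every $z$, keeping $\sum_z t_i(z)\le b_i$. We now cover the arcs at $z$ with exactly $t_i=t_i(z)$ triangles of type $i$, and all others rainbow.

Measure sizes in units of $n/4$, suppress errors $o(1)$, and write $r$ for $r(z)$. Then
\[ |P_j|=1-h_j^+,\qquad|Q_j|=1-h_j^-,\qquad\sum_j h_j^\pm=1-r,\qquad h_0\ge h_i. \]
Hence $h_0\ge(1-r)/2$ and $w_i\le t_i\le w_i+r\le\frac23(1+r)$. We also obtain
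\begin{gather}
|P_i|+|Q_i|,\quad|P_0|+|P_i|,\quad|Q_0|+|Q_i|\ \ge\ 1+r\ \ge\ t_i+\tfrac13,\label{room1}\\
|Q_i|+|Q_{i'}|-|P_0|,\quad|P_i|+|P_{i'}|-|Q_0|\ \ge\ r+h_0\ \ge\ \tfrac12.\label{room2}
\end{gather}
Put $\bar p_i=\max\{0,|Q_i|-\frac1{10}\}$ and $\bar q_i=\max\{0,|P_i|-\frac1{10}\}$. By (\ref{room1}), $t_i\le\bar p_i+\bar q_i$. Moreover $\sum_i\min\{t_i,\bar p_i\}\ge|P_0|$. This is trivial if no $\bar p_i$ is less than $t_i$, follows from (\ref{room1}) if exactly one is, and follows from (\ref{room2}) otherwise. Similarly $\sum_i\min\{t_i,\bar q_i\}\ge|Q_0|$.

Thus we can split $t_i=p_i+q_i$, into whole numbers of vertices, with $0\le p_i\le\bar p_i$, $0\le q_i\le\bar q_i$, $\sum p_i=|P_0|$ and $\sum q_i=|Q_0|$. Greedily match $p_i$ vertices of $P_0$ into $Q_i$, and $q_i$ vertices of $Q_0$ into $P_i$.

Let $P_i'$ and $Q_i'$ be what is left. Each family has total size $d'=3+r-g_0\ge1$, and
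\[ d'-|P_i'|-|Q_i'|=t_i-\tfrac12(h_{i'}+h_{i''}-h_0-h_i)\ge\tfrac13r+\tfrac12h_0\ge\tfrac14. \]
Each vertex misses only $o(n)$ of the arcs between $P_i'$ and $Q_{i'}'$. Suppose nonempty sets $S\subseteq\bigcup P'_i$ and $T\subseteq\bigcup Q'_i$ span no such arc. If they share a color $i$, their total size is at most $|P_i'|+|Q_i'|+o(1)<d'$. If they share none, both have size $o(1)$. So Hall's theorem gives a perfect matching, and it yields rainbow triangles at $z$.

\smallskip
\emph{The remainder.}
The uncovered arcs of color $0$ now have maximum degree $o(n)$, and each has $n/4-o(n)$ apexes of every type. Cover them greedily, with exactly as many triangles of type $i$ as the current $b_i$, using $o(n)$ arcs at each vertex.

The remaining graph $G^*$, on the vertices outside $X$, has equally many arcs of colors $1,2,3$. It is a blow-up, with $o(n)$ arcs missing at each vertex, of the Cayley digraph $\Gamma$ of $\Z_3\times\Z_2^2$ with generators $(1,i)$, $i\ne0$. Let $\T$ consist of all its triangles, and let $\phi$ record two differences of color counts. Then $G^*$ is admissible.

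Constant weights $2/n$ give (C1). The links in $\Gamma$ are hexagons, which gives (C2), and (C3) is immediate. Copies of $\Gamma$ give (C4).

For (C5), move closed walks onto a copy of $\Gamma$ one vertex at a time. Each move subtracts a walk $vuv'u'$ with $v,v'$ in the same part. This is fillable by means of a walk from $u$ to $u'$ in the common link of $v$ and $v'$. We are left with a circulation on $\Gamma$, which we write as one closed walk. Its three signed color counts are equal. Now $\Gamma$ is a quotient of the triangular lattice in the plane, with the colors as the three directions. So the walk lifts to a closed walk in that lattice, which is a signed sum of triangles.

Theorem~\ref{exact} therefore decomposes $G^*$. All three cases contradict the choice of our sequence, and Theorem~\ref{latin} is proved. \qed

\section{Discussion}\label{sec-discuss}

Theorem~\ref{local} also applies to undirected graphs: orient each edge and each allowed triangle both ways, and average. For minimum degree $3n/4$, this gives a short new proof of the fractional theorem of Delcourt and Postle \cite{DP}.

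More generally, suppose $\delta(G)\ge(1-d_1)n$ and at most $d_2n$ triangles are forbidden at each edge. Then Theorem~\ref{local} gives a fractional decomposition whenever $4d_1+3d_2\le1$. This improves the range $d_1/0.21+d_2/0.27\le1$ of Delcourt, Lesgourgues and Postle \cite{DLP}. In particular, a $3$-uniform hypergraph of minimum codegree at least $2(n-1)/3$ contains a fractional Steiner triple system. The constant $2/3$ is optimal, as one sees by forbidding the triples transversal to three equal parts; compare \cite{DLP}.

Two questions remain. The first is the Daykin--H\"aggkvist conjecture for small orders, about which our argument says nothing. The second is whether, for large $n$, the strict inequality $\delta(G)>3n/2$ forces a $K_3$-decomposition of every locally balanced graph.

\begin{thebibliography}{99}

\bibitem{ABLP} J.~Allsop, C.~Bowtell, T.~Lesgourgues and K.~Petrova, Improved bounds on completion of partial Latin squares. arXiv:2609.37877.

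\bibitem{Min} B.~Barber, S.~Glock, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, Minimalist designs. \emph{Random Structures Algorithms} 57 (2020), 47--63.

\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, Edge-decompositions of graphs with high minimum degree. \emph{Adv. Math.} 288 (2016), 337--385.

\bibitem{BKLOT} B.~Barber, D.~K\"uhn, A.~Lo, D.~Osthus and A.~Taylor, Clique decompositions of multipartite graphs and completion of Latin squares. \emph{J. Combin. Theory Ser. A} 151 (2017), 146--201.

\bibitem{Bart} P.~Bartlett, Completions of $\eps$-dense partial Latin squares. \emph{J. Combin. Des.} 21 (2013), 447--463.

\bibitem{BD} F.C.~Bowditch and P.J.~Dukes, Fractional triangle decompositions of dense 3-partite graphs. \emph{J. Comb.} 10 (2019); arXiv:1510.08998.

\bibitem{CH} A.G.~Chetwynd and R.~H\"aggkvist, Completing partial $n\times n$ Latin squares where each row, column and symbol is used at most $cn$ times. Report, University of Stockholm, 1985.

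\bibitem{DH} D.E.~Daykin and R.~H\"aggkvist, Completion of sparse partial Latin squares. In \emph{Graph Theory and Combinatorics (Cambridge, 1983)}, Academic Press, 1984, 127--132.

\bibitem{DLP} M.~Delcourt, T.~Lesgourgues and L.~Postle, Triangle decompositions of two-dimensional simplicial complexes. arXiv:2611.28360.

\bibitem{DP} M.~Delcourt and L.~Postle, A proof of Nash-Williams' conjecture. arXiv:2606.11178.

\bibitem{EGJ} S.~Ehard, S.~Glock and F.~Joos, Pseudorandom hypergraph matchings. \emph{Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{Erd} P.~Erd\H{o}s, On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} 2 (1964), 183--190.

\bibitem{Gar} K.~Garaschuk, \emph{Linear methods for rational triangle decompositions}. Ph.D. thesis, University of Victoria, 2014.

\bibitem{Gus} T.~Gustavsson, \emph{Decompositions of large graphs and digraphs with high minimum degree}. Ph.D. thesis, University of Stockholm, 1991.

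\bibitem{HC} H.~He and G.~Cheng, Fractional triangle decompositions at partite minimum degree $4n/5$. arXiv:2609.31758.

\bibitem{Kee} P.~Keevash, The existence of designs. arXiv:1401.3665.

\bibitem{LM} N.~Linial and R.~Meshulam, Homological connectivity of random 2-complexes. \emph{Combinatorica} 26 (2006), 475--487.

\bibitem{NW} C.St.J.A.~Nash-Williams, An unsolved problem concerning decomposition of graphs into triangles. In \emph{Combinatorial Theory and its Applications III}, North-Holland, 1970, 1179--1183.

\bibitem{Wan} I.M.~Wanless, A generalisation of transversals for Latin squares. \emph{Electron. J. Combin.} 9 (2002), R12.

\bibitem{YF} S.~Yu and T.~Feng, On the completion of $\eps$-dense partial Latin squares. arXiv:2606.31143.

\end{thebibliography}

\end{document}
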